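# Counterexamples to Hardt's conjecture on the inner distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hardt conjectured that the inner distance of a subanalytic set is subanalytic. We disprove this. On the quartic surface $x^2+ty^2=t^4$, the distance to the singular point is not even definable in $\mathbb R_{\mathrm{an},\exp}$. We also show that every semialgebraic gradient flow can be recovered from an inner distance. Consequently, the conjecture cannot be repaired by passing to the Pfaffian closure, and some compact set definable in an o-minimal structure has an inner distance that defines the integers.

## 1. Introduction

Let $X\subset\mathbb R^n$ be compact, connected and subanalytic. Its *inner distance* $d_X(p,q)$ is the infimum of the lengths of curves in $X$ from $p$ to $q$. Hardt's conjecture [H], from 1982, asserts that $d_X$ is subanalytic.

### Previous results

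Tamm [T] proved that the distance on a compact analytic Riemannian manifold is subanalytic. For singular sets, Kurdyka and Orro [KO] proved that $d_X$ is equivalent to a subanalytic distance, with constants arbitrarily close to $1$. Koval [Ko] records the conjecture as open and [KO] as the best result towards it. I know of no later resolution.

Geodesics at singular points were studied by Bernig and Lytchak [BL], by Melrose and Wunsch [MW] for cones, and by Grandjean and Grieser [GG] for cusps. It is known that an inner distance need not be definable in the same o-minimal structure as the set (see [NVV]). For example, the distance on a circle is not semialgebraic, although it is subanalytic.

### New results

All structures expand the real field, and "definable" allows real parameters; see [DM] for background. The bounded subanalytic sets are the bounded sets definable in $\mathbb R_{\mathrm{an}}$. We write $\mathcal P(\mathcal R)$ for the Pfaffian closure of an o-minimal structure $\mathcal R$. It is o-minimal [S], and $\mathcal P(\mathbb R_{\mathrm{an}})$ contains $\mathbb R_{\mathrm{an},\exp}$.

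**Theorem A.** *Let*
$$X=\{(t,y,x)\in\mathbb R^3:\ x^2+ty^2=t^4,\ \ 0\le t\le 1,\ \ y^2\le t^3\},$$
*and let $U$ be any neighbourhood of $0$ in $X$.*

1. *The function $d_X(0,\cdot)$ on $U$ is not definable in $\mathbb R_{\mathrm{an},\exp}$. In particular, Hardt's conjecture is false.*
2. *The function $d_X$ on $U\times U$ is not definable in any polynomially bounded structure.*

This $X$ is a topological disc, cut out of a real $D_5$ singularity.

For the next result, let $f(t,w,\mu)$ be a smooth semialgebraic function on an open semialgebraic set $\Omega\subset\mathbb R\times\mathbb R^n\times\mathbb R^m$. Let $\operatorname{Flow}(f)$ be the set of $(t_0,w_0,t_1,w_1,\mu)$, with $t_0<t_1$, such that
$$dw/dt=\nabla_w f(t,w,\mu)$$
has a solution in $\Omega$ on $[t_0,t_1]$ with $w(t_i)=w_i$.

**Theorem B.** *For every such $f$ there is a compact connected semialgebraic set $X_f$ such that $\operatorname{Flow}(f)$ is definable in $(\mathbb R,+,\cdot,d_{X_f})$.*

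**Theorem C.**

1. *There is a compact connected semialgebraic set $X_*$ such that $d_{X_*}$ is not definable in $\mathcal P(\mathcal R)$ for any polynomially bounded o-minimal $\mathcal R$ with analytic cell decomposition. This includes $\mathcal R=\mathbb R_{\mathrm{an}}$.*
2. *There is a compact connected set $Y$, definable in an o-minimal structure, such that $(\mathbb R,+,\cdot,d_Y)$ defines $\mathbb Z$. Thus $d_Y$ is definable in no o-minimal structure.*

Neither a complex structure nor finite smoothness and convexity saves the conjecture.

**Theorem D.** *The inner distance is not subanalytic on the complex cusp $\{(x,y)\in\mathbb C^2: y^2=x^3,\ |x|\le1\}$. For each $k\ge2$, it is not subanalytic on the closed convex $C^{2k}$ surface*
$$z^2+r^2+r^{2k+1}=1,\qquad r=\sqrt{x^2+y^2}.$$

I do not decide whether the inner distance of every *semialgebraic* set is definable in *some* o-minimal structure. By Theorem B, a positive answer would imply that all trajectories of polynomial gradient fields are non-oscillating.

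### Method

The starting point is an idea of Graham and Kantor [GK]. They treat the eikonal equation at a singular boundary as a characteristic initial value problem. The characteristic field vanishes on the initial set, and the solution is selected by the unique smooth "characteristic integral curve" of $v\,dw/dv=V(v,w)$ leaving a zero.

We apply this selection principle at the singular point of $X$, to the second transverse derivative of the distance. There the operator is $v^2\,d/dv$. The characteristic integral curve is still unique, and we show that it computes the true distance. However, its Taylor series diverges.

Theorem B reverses the procedure. We prescribe the characteristics and construct a set whose degenerate eikonal equation has them.

### Results used

Besides basic o-minimality, we use the following four facts.

**(F1)** A function on $(0,\delta)$ definable in $\mathbb R_{\mathrm{an}}$ has a convergent Puiseux expansion at $0$. If a function definable in $\mathbb R_{\mathrm{an},\exp}$ has an asymptotic expansion $\sum_{n\ge0}c_nv^n$ as $v\to0^+$, then this series converges near $0$ [DMM, §5].

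**(F2)** [LS, Main Theorem and Corollary 1] Suppose $\mathcal R$ is o-minimal with analytic cell decomposition. Every $\mathcal P(\mathcal R)$-definable set is a finite union of coordinate projections of sets $A\cap W$ of the following kind. The set $A$ is $\mathcal R$-definable. The set $W$ is a $\mathcal P(\mathcal R)$-definable embedded submanifold of an $\mathcal R$-definable $C^2$ manifold $M$. There is an $\mathcal R$-definable $C^1$ distribution $\mathcal D$ on $M$ with $T_pW=\mathcal D_p$ for all $p\in W$.

**(F3)** Let $\mathcal R$ be polynomially bounded and o-minimal. Let $g_0,\dots,g_N$ be positive germs at $+\infty$, definable in an o-minimal expansion of $\mathcal R$. Suppose $(g_0,\dots,g_N)$ takes values in an $\mathcal R$-definable set of dimension at most $N$. Then $\sum r_j\log g_j$ is bounded for some real $r_j$, not all zero. This is the valuation inequality of [D], applied to the elementary extension of $\mathcal R$ generated by the germs: its value group has dimension at most $N$ over the field of exponents.

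**(F4)** [RSS, §2.3] For every solution $H:(0,1]\to\mathbb C$ of $x^2H'=(1-i)H-x$, we have $H(0^+)=0$, and the structure $\mathbb R_{\mathrm{an},H}=(\mathbb R_{\mathrm{an}},\operatorname{Re}H,\operatorname{Im}H)$ is o-minimal.

## 2. Proof of Theorem A

### 2.1. The eikonal equation along a geodesic

Let $\gamma$ be the curve $(t,t^{3/2},0)$ in $X$, parametrized by its arc length
$$\sigma=\tfrac8{27}\big((1+\tfrac94t)^{3/2}-1\big).$$
The set $C=\{(t,y):y\ge|t|^{3/2}\}$ is convex, and the projection of $X$ to the $(t,y)$-plane misses its interior. For $(t,y,x)\in X$, let $\sigma$ be the signed arc length along $\partial C$ of the point of $C$ nearest to $(t,y)$.

The nearest-point map to a convex set is 1-Lipschitz, and the cylinder $\partial C\times\mathbb R$ is intrinsically a plane. Hence
$$(\sigma,x):X\to\mathbb R^2\quad\text{does not increase lengths of curves.}\tag{1}$$

Let $\nu$ be the signed distance from $\partial C$, positive outside $C$. Near a point of $\gamma$ with $0<t<1$, the Euclidean metric is
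$$(1+\kappa\nu)^2d\sigma^2+d\nu^2+dx^2,\qquad \kappa=\tfrac34t^{-1/2}(1+\tfrac94t)^{-3/2}.$$
Here and below, $t$ in a coefficient means its value at $\gamma(\sigma)$.

The surface is $x^2=G$, where $G=t^4-ty^2$. On $\gamma$ we have $G=0$ and
$$\partial_\nu G=|\nabla G|=2t^{5/2}(1+\tfrac94t)^{1/2}.$$
So near $\gamma$, the surface is an analytic graph $\nu=x^2/|\nabla G|+O(x^4)$, and $(\sigma,x)$ are semialgebraic coordinates on it. Its metric is
$$g=\big(1+qx^2+O(x^4)\big)d\sigma^2+O(x^3)\,d\sigma\,dx+\big(1+O(x^2)\big)dx^2,\tag{2}$$
where
$$q=\frac{2\kappa}{|\nabla G|}=\frac34\,t^{-3}(1+\tfrac94t)^{-2}.$$
The errors are uniform on compact subarcs of $\gamma\cap\{0<t<1\}$.

For $u=\sigma+\frac12A(\sigma)x^2$, formula (2) gives
$$|du|_g^2=1+(A'+A^2-q)x^2+O(x^4).\tag{3}$$
To second order, the eikonal equation is therefore
$$A'+A^2=q.\tag{4}$$

Put $v=\sqrt{9t/(4+9t)}$ and $\lambda=3\sqrt3/2$. Then
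$$\frac{d\sigma}{dv}=\frac89\,v(1-v^2)^{-5/2},\qquad \sqrt q=\frac{27\sqrt3}{16}\,\frac{(1-v^2)^{5/2}}{v^3},\qquad \sqrt q\,\frac{d\sigma}{dv}=\frac\lambda{v^2}.$$
With $A=\sqrt q\,w$, equation (4) becomes
$$v^2\frac{dw}{dv}=\lambda(1-w^2)+\Big(3v+\frac{5v^3}{1-v^2}\Big)w.\tag{5}$$
The right side vanishes at $(v,w)=(0,1)$, where its $w$-derivative is $-2\lambda$.

### 2.2. The characteristic integral curve

The following classical fact replaces the existence and uniqueness theorem of [GK, §3].

**Lemma 1.** *Let $V$ be real analytic near $(0,w_0)$, with $V(0,w_0)=0$ and $V_w(0,w_0)=-m<0$. Then $v^2w'=V(v,w)$ has a unique formal power series solution $\hat w$ with constant term $w_0$. It has a unique germ of solution with $w(0^+)=w_0$, and $\hat w$ is the asymptotic expansion of that solution.*

*Proof.* Since $m\neq0$, comparing coefficients determines $\hat w$ recursively. Let $P_n$ be its truncation to degree $n$, and put $B_\pm=P_n\pm Mv^{n+1}$. For a constant $c_n$ independent of $M$,
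$$v^2B_\pm'-V(v,B_\pm)=(c_n\pm mM)v^{n+1}+O(v^{n+2}).$$
Choose $M>|c_n|/m$. The region $B_-\le w\le B_+$ is then forward invariant over some interval $(0,v_n]$. Take solutions starting at $(\eta,P_n(\eta))$ and let $\eta\to0$. By Arzelà–Ascoli, a subsequence converges to a solution lying in this region on all of $(0,v_n]$.

If two solutions tend to $w_0$, their difference $\phi$ satisfies $v^2\phi'=h(v)\phi$ with $h<0$ near $0$. Thus $|\phi|$ is nonincreasing near $0$ and has limit $0$ at $0$, so $\phi=0$. In particular, the germ constructed above does not depend on $n$. ∎

Let $w$ be the solution of (5) with $w(0^+)=1$, and put $S=\sqrt q\,w$. This is a positive solution of (4) on some interval $(0,\sigma_*)$.

### 2.3. It computes the distance

For $0\le a<b<\sigma_*$, let $p(b,h)$ be the point near $\gamma(b)$ with coordinates $(\sigma,x)=(b,h)$. Define
$$\Sigma(a,b)=\lim_{h\to0}\frac2{h^2}\Big(d_X\big(\gamma(a),p(b,h)\big)-(b-a)\Big).$$

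**Lemma 2.** *These limits exist, and $\Sigma(0,b)=S(b)$. For fixed $b$ there is $c>0$ such that, for all small $a>0$,*
$$0<\Sigma(a,b)-\Sigma(0,b)\le e^{-c/\sqrt a}.\tag{6}$$

*Proof.* Write $\Sigma_-$ and $\Sigma_+$ for the lower and upper limits. Fix $\sigma_0>0$ with $a\le\sigma_0<b$. Let $N$ and $D$ solve $J''=qJ$, with
$$N(\sigma_0)=D'(\sigma_0)=1,\qquad N'(\sigma_0)=D(\sigma_0)=0.$$
Both are positive and increasing after $\sigma_0$, and $D'N-N'D=1$.

*Upper bound.* Follow $\gamma$ from $a$ to $\sigma_0$, and then follow the curve $x=hD(\sigma)/D(b)$. By (2) and integration by parts, the length is
$$b-a+\frac12\int_{\sigma_0}^b(x'^2+qx^2)\,d\sigma+O(h^4)=b-a+\frac{h^2}2\frac{D'(b)}{D(b)}+O(h^4).$$
Hence $\Sigma_+(a,b)\le D'(b)/D(b)$.

*Lower bound.* Let $A$ solve (4) on a neighbourhood of $[\sigma_0,b]$. Assume that either $A(\sigma_0)=0$ or $a=\sigma_0$. We claim that $\Sigma_-(a,b)\ge A(b)$.

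It suffices to consider curves from $\gamma(a)$ to $p(b,h)$ of length at most $b-a+|A(b)|h^2$. By (1), the $(\sigma,x)$-image of such a curve lies in an ellipse with foci $(a,0)$ and $(b,h)$ and minor axis $O(|h|)$. It is therefore within $O(|h|)$ of $[a,b]\times\{0\}$.

Fix a coordinate rectangle around $\gamma([\sigma_0,b])$. If $a=\sigma_0$, consider the whole curve. Otherwise, consider the part after the last time that $\sigma=\sigma_0$. For small $h$, this part ends in the rectangle and cannot meet its boundary, so it stays inside.

On this part, (3) gives $|du|_g\le1+O(h^4)$ for $u=\sigma+\frac12Ax^2$. In both cases, $u$ goes from $\sigma_0$ to $b+\frac12A(b)h^2$. The rest of the curve has length at least $\sigma_0-a$, by (1). The total length is thus at least
$$b-a+\tfrac12A(b)h^2-O(h^4),$$
which proves the claim.

*Conclusion.* For $a=\sigma_0$, take $A=(N+kD)'/(N+kD)$ and let $k\to+\infty$. This gives $\Sigma(\sigma_0,b)=D'(b)/D(b)$. For $a=0$, take $A=N'/N$. This gives
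$$\frac{N'(b)}{N(b)}\le\Sigma_-(0,b)\le\Sigma_+(0,b)\le\frac{D'(b)}{D(b)}.$$
Also $S=(N+kD)'/(N+kD)$ with $k=S(\sigma_0)>0$. So $S(b)$ lies strictly between the two outer terms, which differ by $1/(N(b)D(b))$.

Near $0$, the function $q$ is comparable to $\sigma^{-3}$. For small $\sigma_0$, comparison with a constant coefficient equation gives
$$N(b)\ge N(2\sigma_0)\ge\cosh(c_1\sigma_0^{-1/2}),\qquad D(b)\ge b-\sigma_0,$$
with $c_1>0$. Letting $\sigma_0\to0$ proves $\Sigma(0,b)=S(b)$. The same bounds prove (6). ∎

### 2.4. Divergence

**Lemma 3.** *The formal solution $\hat w=1+O(v)$ of (5) diverges.*

*Proof.* In the variable $z=-4/(9t)=1-v^{-2}$, the equation $d^2J/d\sigma^2=qJ$ becomes
$$z(1-z)J_{zz}+\big(\tfrac52-2z\big)J_z=\tfrac{27}{16}\,zJ.\tag{7}$$
Solutions of (5) correspond to lines of solutions of (7) through $dJ/J=\lambda w\,v^{-2}dv$.

Suppose $\hat w$ converges. Continuation around a large circle in the complex $z$-plane replaces $v$ by $-v$. It therefore interchanges the two logarithmic differentials
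$$\lambda\hat w(v)v^{-2}dv\qquad\text{and}\qquad-\lambda\hat w(-v)v^{-2}dv.$$
They are distinct because $\hat w(0)=1$. So the monodromy of (7) around this circle interchanges two distinct lines, and has trace $0$. We show that its trace in fact has absolute value at least $2$.

The finite singular points of (7) are $z=0$, with exponents $0,-\frac32$, and $z=1$, with exponents $0,\frac32$. For a Frobenius solution $\sum k_nz^{n+\mu_0}$, put $\mu=n+\mu_0$. The coefficients satisfy
$$\mu(\mu+\tfrac32)k_n=\mu(\mu-1)k_{n-1}+\tfrac{27}{16}k_{n-2},\qquad k_0=1,\quad k_{-1}=0.$$
For $\mu_0=0$, all $k_n$ are nonnegative. Call this solution $J_1$. For $\mu_0=-\frac32$, call the solution $J_2$. Its coefficients $k_0,\dots,k_5$ are
$$1,\quad-\frac32,\quad\frac{33}{16},\quad-\frac7{32},\quad\frac{681}{2560},\quad\frac{573}{5120}.$$
The recurrence shows that all later coefficients are positive, and the first four sum to $43/32>0$. Both series converge for $0<z<1$.

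At $z=1$, take the basis
$$E_1=1+O(1-z),\qquad E_2=(1-z)^{3/2}\big(1+O(1-z)\big),$$
where the $O$-terms are holomorphic. Write $J_i=\alpha_iE_1+\beta_iE_2$ on $(0,1)$. The coefficients above give $\alpha_i=J_i(1^-)>0$.

The power series $J_1$ and $z^{3/2}J_2$ have only finitely many negative coefficients. Their second derivatives are therefore bounded below on $(0,1)$. As $z\to1^-$, these derivatives equal $\frac34\beta_i(1-z)^{-1/2}+O(1)$. Hence $\beta_i\ge0$.

The monodromy around $0$ is $\operatorname{diag}(1,-1)$ in the basis $J_1,J_2$. The monodromy around $1$ is $\operatorname{diag}(1,-1)$ in the basis $E_1,E_2$. Their product has trace
$$2\,\frac{\alpha_1\beta_2+\alpha_2\beta_1}{\alpha_1\beta_2-\alpha_2\beta_1}.$$
The denominator is nonzero because $J_1,J_2$ are independent. Both products in it are nonnegative, so the trace has absolute value at least $2$. This is a contradiction. ∎

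**Proof of Theorem A.** Suppose $d_X(0,\cdot)$ is definable in $\mathbb R_{\mathrm{an},\exp}$ near $0$. Limits are first-order definable, so Lemma 2 shows that the germs of $S$ and $w$ are definable. By Lemmas 1 and 3, $w$ has a divergent asymptotic power series. This contradicts (F1).

If $d_X$ is definable near $(0,0)$ in some structure, then so is the function of $a$ in (6), for small $b$. Its reciprocal grows faster than every power of $1/a$. So the structure is not polynomially bounded. ∎

## 3. Proof of Theorem B

### 3.1. Construction

Put $\theta=\arctan t$ and $F=(1+t^2)f$. The differential equation becomes $dw/d\theta=\nabla_wF$. Define
$$V=\partial_\theta F+\tfrac12|\nabla_wF|^2.$$
This is a smooth semialgebraic function of $(t,w,\mu)$, since $\partial_\theta=(1+t^2)\partial_t$.

For an $H^1$ path $w(\theta)$ in $\Omega$ with $\mu$ fixed, the classical Hamilton–Jacobi completion of the square gives
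$$\int_{\theta_0}^{\theta_1}\big(\tfrac12|w'|^2+V\big)d\theta=F_1-F_0+\frac12\int_{\theta_0}^{\theta_1}|w'-\nabla_wF|^2d\theta,\tag{8}$$
where $F_0,F_1$ are the values of $F$ at the endpoints.

Exhaust $\Omega$ by the compact sets
$$K_R=\{p\in\Omega:|p|\le R,\ \operatorname{dist}(p,\Omega^c)\ge1/R\},\qquad R\ge1.$$
Let $P$ be the set of $(t,w,\mu,R,\varepsilon)$ such that
$$R\ge1,\qquad(t,w,\mu)\in K_R,\qquad0<\varepsilon\le\min(1/40,1/R),\qquad\varepsilon|V|\le1.$$
On $P$ define the bounded injective semialgebraic map
$$\Phi=\big((1+\varepsilon^4V)(\cos\theta,\sin\theta),\ \varepsilon,\ \varepsilon R,\ \varepsilon\mu,\ \varepsilon^2w\big).$$
The potential $V$ is chosen so that $\theta+\varepsilon^4F$ solves the eikonal equation on the image through order $\varepsilon^4$.

Let $X_f$ be the union of $\overline{\Phi(P)}$ and the half circle $\{(\cos\theta,\sin\theta,0):|\theta|\le\pi/2\}$. It is compact and semialgebraic. It is connected, because decreasing $\varepsilon$ joins each point of $\Phi(P)$ to the half circle. Each set $P\cap\{\varepsilon\ge\varepsilon_0\}$ with $\varepsilon_0>0$ is compact, so every point of $X_f$ with $\varepsilon>0$ lies in $\Phi(P)$.

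### 3.2. A length estimate

Write points of $X_f$ as $(r\cos\theta,r\sin\theta,Z)$. Then $|r-1|\le\varepsilon^3$ everywhere on $X_f$.

Consider a curve of length $L$ whose endpoints both have $\varepsilon=\eta\ge0$, and whose angle increases by $\Delta\in(0,\pi)$. Let $E$ be the maximum of $\varepsilon$ on the curve, and let $\ell$ be the length of its $Z$-component. Minkowski's inequality gives $L^2\ge(1-E^3)^2\Delta^2+\ell^2$. Therefore
$$4(E-\eta)^2\le\ell^2\le L^2-\Delta^2+2\pi^2E^3.\tag{9}$$
Since $2\pi^2E\le\frac12$, it follows that
$$E\ge2\eta\quad\Longrightarrow\quad L^2-\Delta^2\ge E^2/2.\tag{10}$$

Taking $\eta=0$ shows that the inner distance between two points of the half circle is their angular distance. Thus $\Delta=\arctan t_1-\arctan t_0$ is definable from $d_{X_f}$.

### 3.3. Recovering the flow

Put $p_i^\eta=\Phi(t_i,w_i,\mu,R,\eta)$. We claim that a tuple $(t_0,w_0,t_1,w_1,\mu)$ with $t_0<t_1$ lies in $\operatorname{Flow}(f)$ if and only if, for some $R$, both $(t_i,w_i,\mu)$ lie in $K_R$ and
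$$\liminf_{\eta\to0^+}\frac{d_{X_f}(p_0^\eta,p_1^\eta)-\Delta}{\eta^4}\le F_1-F_0.\tag{11}$$
This condition is first-order, so the claim proves the theorem.

Suppose a solution joins the endpoints. It lies in some $K_R$. Its image under $\Phi$, with $\varepsilon=\eta$ small and constant, has length
$$\Delta+\eta^4\int\big(\tfrac12|w'|^2+V\big)d\theta+O(\eta^8).$$
Now (8) gives (11).

Conversely, assume (11). Along a sequence $\eta\to0$, choose curves from $p_0^\eta$ to $p_1^\eta$ of length
$$L\le\Delta+\eta^4\big(F_1-F_0+o(1)\big).$$
By (10), $E<2\eta$ for small $\eta$. Then (9) gives $\ell=O(\eta^{3/2})$.

The components of $Z$ include $\varepsilon$, $\varepsilon R$ and $\varepsilon\mu$. So along these curves $\varepsilon/\eta\to1$ uniformly, and the coordinates $R,\mu$ converge uniformly to their endpoint values. In particular, $(t,w,\mu)$ stays in the fixed compact set $K_{R+1}$. Hence $V$ and $w$ are uniformly bounded, and $r=1+O(\eta^4)$.

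Parametrize each curve with constant speed by $\tau\in[0,1]$, and put $W_\eta=(\varepsilon/\eta)^2w$. We have
$$L^2\ge\int_0^1\big(r^2\dot\theta^2+\eta^4|\dot W_\eta|^2\big)d\tau,\qquad r^2\ge1+2\varepsilon^4V,\qquad\int_0^1\dot\theta\,d\tau=\Delta.$$
Consequently,
$$L^2-\Delta^2\ge\int_0^1(\dot\theta-\Delta)^2d\tau+\eta^4\int_0^1\Big(2(\varepsilon/\eta)^4V\dot\theta^2+|\dot W_\eta|^2\Big)d\tau.\tag{12}$$
Since $|\dot\theta|\le2L$, this shows that $\dot\theta\to\Delta$ in $L^2$ and that $W_\eta$ is bounded in $H^1$.

Pass to a subsequence such that $W_\eta\to W$ weakly in $H^1$ and uniformly. The coordinate $w$ also converges uniformly to $W$, and $\theta$ converges uniformly to $\theta_0+\Delta\tau$. The limit path lies in $K_{R+1}$ and has the prescribed endpoints.

Divide (12) by $2\Delta\eta^4$ and use weak lower semicontinuity. Parametrizing the limit by $\theta$, we obtain
$$F_1-F_0\ge\int_{\theta_0}^{\theta_1}\big(\tfrac12|W'|^2+V\big)d\theta.$$
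By (8), $W'=\nabla_wF$. This proves the claim. ∎

## 4. Proof of Theorem C

### 4.1. Two special functions

Let $\zeta(s,a)=\sum_{n\ge0}(n+a)^{-s}$ be the Hurwitz zeta function, for $s>1$ and $a>0$. Put
$$G(x)=\int_0^\infty\frac{e^{-t/x}}{1-i-t}\,dt,\qquad x>0.$$

**Lemma 4.** *There is a compact connected semialgebraic set $X_*$ such that $\zeta$ and $G$ are definable in $(\mathbb R,+,\cdot,d_{X_*})$.*

*Proof.* On the domain $t>0$, $w_1<1$, set
$$h=w_2\Big(c_1+\frac{c_2}{1-w_1}+\frac{c_3(1-t)+c_4}{(1-t)^2+1}\Big),$$
$$f=-\frac{w_1^2}2+\Big(\frac{s-1}t-a\Big)\frac{w_2^2}2+\delta w_3h.$$
The parameters are $\mu=(s,a,c_1,\dots,c_4,\delta)$. Let $X_*=X_f$.

At $\delta=0$, the flow defines $w_1=e^{-t}$ for $t>0$. Using the initial value $w_2(1)=e^{-a}$, it then defines $w_2=t^{s-1}e^{-at}$.

For $\delta>0$, write $w_3=\delta I$. The gradient system becomes
$$w_1'=-w_1+\delta^2I\,h_{w_1},\qquad w_2'=\Big(\frac{s-1}t-a\Big)w_2+\delta^2I\,h_{w_2},\qquad I'=h.$$
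Start at $t_0>0$ with the above values of $w_1,w_2$ and with $I=0$, and let $\delta\to0$. By continuous dependence on parameters, $I(t_1)$ tends to
$$\int_{t_0}^{t_1}h\big(t,e^{-t},t^{s-1}e^{-at}\big)\,dt.$$
So this integral is definable, uniformly in its parameters. So is its limit as $t_0\to0$ and $t_1\to\infty$, wherever that exists.

The $c_1$-term with $a=1$ gives $\Gamma(s)$. The $c_2$-term gives $\Gamma(s)\zeta(s,a)$. With $s=1$ and $a=1/x$, the last two terms give $\operatorname{Re}G(x)$ and $\operatorname{Im}G(x)$. ∎

### 4.2. Proof of part 1

**Lemma 5.** *Let $\mathcal R$ be o-minimal with analytic cell decomposition. Let $\varphi(s,a)$ be a smooth $\mathcal P(\mathcal R)$-definable function on an open subset of $\mathbb R^2$. There is $N$ such that, for every $k$, the image of*
$$(s,a)\mapsto(s,a,\varphi,\partial_a\varphi,\dots,\partial_a^k\varphi)$$
*lies in an $\mathcal R$-definable set of dimension at most $N$.*

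*Proof.* By (F2), the graph of $\varphi$ is a finite union of projections of sets $A\cap W$. Let $N$ bound their ambient dimensions. Fix one such set, and call the three projected coordinates $s,a,u$.

Call a vector at $p$ *admissible* if it lies in $\mathcal D_p$ and satisfies $ds=0$, $da=1$. We can partition $A\cap M$ into finitely many $\mathcal R$-definable analytic cells $Z$, each of one of two types:

1. $Z$ carries an $\mathcal R$-definable analytic tangent field $\xi$ of admissible vectors;
2. no tangent vector to $Z$ is admissible.

Indeed, on a given cell, choose an admissible tangent vector definably wherever one exists, and apply analytic cell decomposition. The subcells of full dimension have one of the two types. Repeat on the subcells of lower dimension.

For a cell of type 2, the projection of $Z\cap W$ to the $(s,a)$-plane is nowhere dense. Otherwise, definable choice and cell decomposition in $\mathcal P(\mathcal R)$ would give a $C^1$ section over a disc. Its $a$-derivative would be an admissible tangent vector to $Z$.

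For a cell of type 1, the integral curve of $\xi$ through a point of $Z\cap W$ stays in $W$ for short time. To see this, write $\mathcal D$ in local coordinates on $M$ as $dy=B(x,y)\,dx$, and $W$ as $y=\psi(x)$. Along the curve, $y$ and $\psi(x)$ satisfy the same ordinary differential equation with the same initial value.

Along this curve we therefore have $u=\varphi(s,a)$. Hence $\xi^ju=\partial_a^j\varphi$ on $Z\cap W$, for every $j$.

Thus, over a dense set of $(s,a)$, the jets lie in the images of finitely many cells under the $\mathcal R$-definable maps $(s,a,u,\xi u,\dots,\xi^ku)$. The closure of the union of these images has dimension at most $N$. By continuity, it contains all the jets. ∎

Now let $\mathcal R$ also be polynomially bounded, and suppose $d_{X_*}$ is definable in $\mathcal P(\mathcal R)$. Then so is $\zeta$. Let $N$ be given by Lemma 5 for $\varphi=\zeta$. We adapt the valuation argument used in [DMM] for the Riemann zeta function.

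For $0\le j\le N$, define
$$g_j(s,a)=\sum_{n\ge0}(n+a)^{-s}\prod_{l=0}^{j-1}\Big(\frac1{l+a}-\frac1{n+a}\Big).$$
We have
$$\partial_a^k\zeta(s,a)=(-1)^ks(s+1)\cdots(s+k-1)\,\zeta(s+k,a).$$
So each $g_j$ is a linear combination of the $\partial_a^k\zeta$, with coefficients rational in $s,a$. By Lemma 5, $(g_0,\dots,g_N)$ takes values in an $\mathcal R$-definable set of dimension at most $N$.

Substitute $a=1+1/\log s$, which is definable in $\mathcal P(\mathcal R)$, and let $s\to\infty$. In $g_j$, the terms with $n<j$ vanish. The remaining terms are positive, and the term $n=j$ dominates. Thus
$$\log g_j=-s\log(j+1+1/\log s)+O(1).$$
By (F3), there are real $r_j$, not all zero, such that $s\,\Lambda(1/\log s)$ is bounded, where
$$\Lambda(\eta)=\sum_{j=0}^Nr_j\log(j+1+\eta).$$
The function $\Lambda$ is analytic at $0$. It is not identically zero, since its derivative is a rational function with a pole. Hence $|\Lambda(1/\log s)|\ge c(\log s)^{-p}$ for large $s$, for some $c>0$ and $p\ge0$. This contradicts boundedness and proves part 1. ∎

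### 4.3. Proof of part 2

Differentiating under the integral sign gives $x^2G'=(1-i)G-x$. Hence
$$H(x)=G(x)+e^{-(1-i)/x}$$
solves the same equation. By (F4), $\mathbb R_{\mathrm{an},H}$ is o-minimal.

Let $\mathcal C\subset\mathbb R^3$ be the graph of $H$ over $(0,1]$, together with the origin. Choose $p\in X_*$, and put
$$Y=(X_*\times\{0\})\cup(\{p\}\times\mathcal C).$$
This set is compact, connected and definable in $\mathbb R_{\mathrm{an},H}$.

Projection to the first factor is a 1-Lipschitz retraction of $Y$ onto $X_*$. So $d_Y$ restricts to $d_{X_*}$, and it defines $G$ by Lemma 4. The domain of $d_Y$ defines $Y$, and hence $H$. Therefore $d_Y$ defines
$$\operatorname{Re}(H-G)(x)=e^{-1/x}\cos(1/x),\qquad0<x\le1.$$
The zero set of this function defines $\mathbb Z$. ∎

## 5. Proof of Theorem D

Here the obstruction is a logarithmic term, as for the sub-Riemannian spheres of [ABCK].

Near the cusp point, and near a pole of the convex surface, the metric has the form
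$$A(r)^2dr^2+r^2d\theta^2,$$
where $A$ is analytic at $0$, $A(0)=1$, and $A$ is not even.

For the cusp, write $x=ue^{i\theta}$ with $\theta\in\mathbb R/4\pi\mathbb Z$. The metric is $(1+\frac94u)(du^2+u^2d\theta^2)$. Setting $r=u\sqrt{1+9u/4}$ gives
$$A=\frac{1+9u/4}{1+27u/8}=1-\tfrac98r+O(r^2).$$
For the convex surface,
$$A^2=1+\frac{\big(r+(k+\frac12)r^{2k}\big)^2}{1-r^2-r^{2k+1}},$$
whose first odd term is $(2k+1)r^{2k+1}$.

Fix a small $b>0$. For $0<c<b$, consider the geodesic that descends from $r=b$ to $r=c$ and returns to $r=b$. By Clairaut's relation, its angle and length are
$$\Theta(c)=2\int_c^b\frac{cA(r)\,dr}{r\sqrt{r^2-c^2}},\qquad L(c)=2\int_c^b\frac{rA(r)\,dr}{\sqrt{r^2-c^2}}.$$

These geodesics minimize length. On the convex surface, their length is $O(b)$, which is less than the injectivity radius. On the full cusp, parametrized by $(\tau^2,\tau^3)$, the metric is the limit as $\delta\to0^+$ of
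$$(\delta+4|\tau|^2+9|\tau|^4)\,|d\tau|^2.$$
These are complete nonpositively curved metrics on $\mathbb C$, so all their geodesics minimize. Our geodesic avoids $\tau=0$, so it is a limit of such geodesics, and it minimizes too.

Let $D(\theta)$ be the inner distance between the points with polar coordinates $(b,0)$ and $(b,\theta)$. Then $D(\Theta(c))=L(c)$. Differentiating
$$L-c\Theta=2\int_c^bA(r)\sqrt{r^2-c^2}\,\frac{dr}r$$
gives $L'=c\,\Theta'$.

Define $B$ by $A(r)=1+r^2B(r^2)$. The substitution $r^2=c^2+x^2$ yields
$$\Theta(c)=2\arccos(c/b)+2c\,I(c^2),\qquad I(\eta)=\int_0^{\sqrt{b^2-\eta}}B(\eta+x^2)\,dx.$$
If $r^{2j+1}$ is the first odd power in $A$, then $B(u)=B_0(u)+u^{j-1/2}B_1(u)$, with $B_0,B_1$ analytic and $B_1(0)\ne0$. So $B^{(j)}(u)=\beta u^{-1/2}+O(1)$ with $\beta\ne0$. When we differentiate $I$, the terms from the upper limit are analytic at $\eta=0$. Hence
$$I^{(j)}(\eta)=\tfrac\beta2\log(1/\eta)+O(1).$$
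By (F1), the germ of $\Theta$ at $0^+$ is not definable in $\mathbb R_{\mathrm{an}}$.

Suppose the inner distance is subanalytic. Then $D$ is definable in $\mathbb R_{\mathrm{an}}$ on $[0,2\pi]$, and is differentiable off a finite set. The function $\Theta$ is analytic and nonconstant on $(0,b)$, with $\Theta(0^+)=\pi$. So $D'(\Theta(c))=c$ for all small $c$ outside a discrete set.

Near $0$, the graph of $\Theta$ therefore lies in the closure of $\{(D'(\theta),\theta)\}$, a definable set of dimension one. Over a small interval $(0,c_0)$, this set is a finite union of disjoint continuous definable graphs. By continuity, $\Theta$ is one of them. This is a contradiction. ∎

## References

[ABCK] A. Agrachev, B. Bonnard, M. Chyba, I. Kupka, *Sub-Riemannian sphere in Martinet flat case*, ESAIM Control Optim. Calc. Var. 2 (1997), 377–448.

[BL] A. Bernig, A. Lytchak, *Tangent spaces and Gromov–Hausdorff limits of subanalytic spaces*, J. Reine Angew. Math. 608 (2007), 1–15.

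[D] L. van den Dries, *T-convexity and tame extensions II*, J. Symbolic Logic 62 (1997), 14–34.

[DM] L. van den Dries, C. Miller, *Geometric categories and o-minimal structures*, Duke Math. J. 84 (1996), 497–540.

[DMM] L. van den Dries, A. Macintyre, D. Marker, *Logarithmic-exponential power series*, J. London Math. Soc. (2) 56 (1997), 417–434.

[GG] V. Grandjean, D. Grieser, *The exponential map at a cuspidal singularity*, arXiv:1205.4554.

[GK] C. R. Graham, J. M. Kantor, *Normal form for edge metrics*, arXiv preprint, July 2012.

[H] R. M. Hardt, *Some analytic bounds for subanalytic sets*, Progr. Math. 27 (1983), 259–267.

[Ko] V. Koval, *A generalization of Clairaut's formula and its applications*, arXiv:2409.02895.

[KO] K. Kurdyka, P. Orro, *Distance géodésique sur un sous-analytique*, Rev. Mat. Univ. Complut. Madrid 10, suppl. (1997), 173–182.

[LS] J.-M. Lion, P. Speissegger, *The theorem of the complement for nested sub-Pfaffian sets*, Duke Math. J. 155 (2010), 35–90; arXiv:math/0602196.

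[MW] R. Melrose, J. Wunsch, *Propagation of singularities for the wave equation on conic manifolds*, Invent. Math. 156 (2004), 235–299.

[NVV] N. Nguyen, A. Valette, G. Valette, *Inner Lipschitz approximation in o-minimal structures*, arXiv:2603.06443.

[RSS] J.-P. Rolin, F. Sanz, R. Schäfke, *Quasi-analytic solutions of analytic ordinary differential equations and o-minimal structures*, Proc. London Math. Soc. 95 (2007), 413–442; arXiv:math/0505073.

[S] P. Speissegger, *The Pfaffian closure of an o-minimal structure*, J. Reine Angew. Math. 508 (1999), 189–211.

[T] M. Tamm, *Subanalytic sets in the calculus of variation*, Acta Math. 146 (1981), 167–199.
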